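\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ret}{Ret}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}\quad}

\title{Flats with holes in the orbits of higher rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a lattice in a simple group of rank $r\geq2$ over a local field, cocompact if the characteristic is positive. We prove that every quasi-action of $\Gamma$ on a metric space of asymptotic dimension less than $r$ has bounded orbits. Nothing else is assumed about the space. Over nonarchimedean fields the bound is sharp.

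The proof shows that an unbounded orbit which coarsely embeds in Hilbert space contains coarse $r$--dimensional flats with holes, and that its bounded sets have strictly smaller growth than the lattice.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a local field. Let $G$ be the group of $k$--points of a connected, simply connected, almost $k$--simple algebraic group of $k$--rank $r\geq 2$, and let $\Gamma$ be a lattice in $G$. Our aim is a higher-dimensional form of the following theorem.

\begin{thm}[Haettel]\label{tree}
Every quasi-action of $\Gamma$ on a tree has bounded orbits.
\end{thm}

Theorem \ref{tree} is proved in \cite{Ha}. Manning had earlier treated $\mathrm{SL}_n(\mathbb Z)$ and some other boundedly generated groups \cite{Man}. Trees have asymptotic dimension at most one, and it turns out that dimension alone is responsible.

\begin{thm}[Bounded orbits below the rank]\label{main}
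Assume that $k$ has characteristic zero or that $\Gamma$ is cocompact. If $\Gamma$ quasi-acts on a metric space $Y$ with $\asdim Y<r$, then the orbits are bounded.
\end{thm}

The space $Y$ need not be geodesic, proper or nonpositively curved. If $k$ is nonarchimedean, then the Bruhat--Tits building of $G$ has asymptotic dimension $r$ \cite{LS}. So in that case $r$ is exactly the least asymptotic dimension of a space on which $\Gamma$ has an unbounded orbit.

\head{Bibliographic note}
Farb proved fixed point theorems below the rank for arithmetic Chevalley groups acting on CAT(0) complexes \cite{Fa}. Bader--Bader--Bader--Sauer recently obtained finite orbits for actions of arithmetic groups on acyclic simplicial complexes of dimension less than the rank \cite{BBBS}. Those results use the local dimension and the topology of a complex, and neither is available in Theorem \ref{main}. Actions on hyperbolic spaces are treated in \cite{Ha,BCFS}, where parabolic actions cannot be excluded. For $G$ itself, Cornulier showed that a continuous isometric action is bounded or proper \cite{Co}. We have no such dichotomy for $\Gamma$. Most of our work concerns orbits that are not proper and grow extremely slowly.

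\head{Flats with holes}
Eskin--Farb \cite{EF} and Wortman \cite{Wo} introduced quasiflats with holes in order to study a lattice through the generic flats of its symmetric space or building. Their holes are the places where a flat leaves the lattice. We allow a second kind of hole, at the places where a given action takes a shortcut.

Let $X$ be the symmetric space or building of $G$. Let $A$ be the group of $k$--points of a maximal split torus, and choose a basepoint $o$ in the corresponding flat. Write $|g|=\dist(o,go)$, and let $\mathfrak e>0$ be the exponential growth rate of $\vol\{g\in G:|g|\leq T\}$. This is also the growth rate of $\Gamma$. Fix an embedding $n\mapsto a_n$ of $\mathbb Z^r$ as a cocompact lattice in $A$. For $x\in G$, let $\pi(x)\in\Gamma$ be an element with $\pi(x)o$ closest to $xo$.

\begin{thm}[Flats with holes]\label{holes}
Let $\Gamma$ be any lattice in $G$. Suppose that it quasi-acts with an unbounded orbit $\Gamma y$ on a metric space $Y$ that coarsely embeds in Hilbert space.
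\begin{itemize}
\item[(i)] For almost every $x\in G$ and every $\e>0$, there is a set $\Omega\subseteq\mathbb Z^r$ of density at least $1-\e$ on which $n\mapsto\pi(xa_n)y$ is a coarse embedding.
\item[(ii)] For every $D$,
\[
\limsup_{T\to\infty}\frac1T\log\#\{\gamma\in\Gamma: |\gamma|\leq T,\ d(y,\gamma y)\leq D\}<\mathfrak e .
\]
\end{itemize}
\end{thm}

Part (ii) is an analogue, for coarse point stabilizers, of the growth gap for discrete subgroups of infinite covolume \cite{Le1,Qu}. Since a coarse stabilizer is not a subgroup, it has no quasi-regular representation to which property (T) could be applied.

\head{Applications}
Theorem \ref{main} applies to quasi-actions on products of fewer than $r$ quasi-trees, and on Euclidean buildings of dimension less than $r$. If $r\geq3$, it applies to every graph that excludes a finite minor, since such graphs have asymptotic dimension at most two \cite{Bon}. For spaces of polynomial growth the restriction on dimension disappears.

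\begin{cor}\label{doubling}
Every quasi-action of a lattice in $G$ on a doubling metric space has bounded orbits.
\end{cor}

This includes all Euclidean spaces and all nilpotent Lie groups. For the line it contains the vanishing of quasimorphisms, due to Burger--Monod \cite{BM}.

\head{Outline}
Call a pair of points of $G$ \emph{short} if they lie near lattice points whose images in $Y$ are close. All of our results come from Theorem \ref{rare}, which says that short pairs are exponentially rare. It is stated in Section \ref{s2} and proved by contradiction.

In Section \ref{s3} we show that if short pairs are only subexponentially rare, then orbits of root groups through a small set of points return often in $Y$. Such returns pass from one root to any root at an acute angle with it. In higher rank this lets us spread them from the small set to nearly all of $\Gamma\backslash G$.

In Section \ref{s4} we deduce that the image of a large piece of a horosphere has small entropy. This produces measures on $G$ that are almost invariant when viewed from $Y$.

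In Section \ref{s5} we apply Kazhdan's argument for property (T) to these measures and find that the orbit is bounded.

Section \ref{s6} contains the proofs of the results above. A cover of small multiplicity forces a short pair on opposite faces of every cube in a flat, and a cube has only polynomially many pairs.

Several of the ideas are borrowed. The entropy estimate follows Kaimanovich--Vershik \cite{KV}. The passage from vanishing entropy to invariance is in the spirit of Nevo--Zimmer \cite{NZ}, and playing noncommuting root groups against each other recalls Einsiedler--Katok \cite{EK}. Lemma \ref{hopf} is a version of Hopf's argument.

\head{Definitions}
A \emph{quasi-action} assigns to each $\gamma\in\Gamma$ a quasi-isometry $z\mapsto\gamma z$ of $Y$, with constants independent of $\gamma$, in such a way that $d(\gamma(\gamma'z),(\gamma\gamma')z)$ is uniformly bounded.

A map is a \emph{coarse embedding} if distances in the image are bounded above and below by functions of distances in the domain, the lower bound tending to infinity.

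We have $\asdim Y\leq n$ if, for every $\lambda$, the space $Y$ is covered by $n+1$ families of uniformly bounded sets, distinct sets in one family being more than $\lambda$ apart. A space of finite asymptotic dimension coarsely embeds in Hilbert space \cite[Chapter 11]{Ro}.

\head{Conventions}
Given a quasi-action, the formula $\sup_{\eta\in\Gamma}d((\eta\gamma)y,(\eta\gamma')y)$ defines a left-invariant pseudometric on $\Gamma$ for which the orbit map is a quasi-isometric embedding. We therefore replace $Y$ by $\Gamma$ with a left-invariant pseudometric, still called $d$.

Simple connectedness of $G$ is only a convenience in Theorem \ref{main}. A lattice in an isogenous group has a finite index subgroup that lifts to the simply connected cover.

\head{Notation}
Let $M=\Gamma\backslash G$, with its $G$--invariant probability measure $m$. Haar measure on $G$ is normalized to match. We use the same letter for a point of $G$ and its image in $M$. A compact set of positive Haar measure in a closed subgroup is also regarded as a uniform probability measure. The norm of a measure is its total variation norm, and $g\mu$ and $\mu g$ denote translates of $\mu$.

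\head{Remarks}
We do not know the optimal bound in Theorem \ref{main} when $k$ is archimedean. Non-cocompact lattices in positive characteristic are left out of that theorem only because the last step needs to fill the holes made by the cusps.

The hypothesis on $Y$ in Theorem \ref{holes}(ii) cannot be dropped. Take nested finite index normal subgroups $\Gamma_i$ with trivial intersection. Add the sets $\{\gamma\in\Gamma_i:|\gamma|\leq T_i\}$ to a finite symmetric generating set. If $T_i$ grows fast enough, the resulting set has growth rate $\mathfrak e$. Each of its powers is countable and compact in $\varprojlim\Gamma/\Gamma_i$, and hence is not dense. So the associated Cayley graph is unbounded.

\section{Short pairs and root groups}\label{s2}

\head{Short pairs}
Let $h(x)=\dist(xo,\Gamma o)$. This is a proper function on $M$. We may assume that $\pi\colon G\to\Gamma$ is Borel and $\Gamma$--equivariant, so that $\mathcal F=\pi^{-1}(1)$ is a fundamental domain. Put
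\[
\delta(x,x')=d(\pi(x),\pi(x'))+h(x)+h(x').
\]
The function $\delta$ is symmetric and $\Gamma$--invariant, and it satisfies the triangle inequality.

Let $Q\subseteq G$ be compact. If $h(x)\leq D$ and $s\in Q$, then $\pi(x)^{-1}\pi(xs)$ lies in a finite set depending only on $D$ and $Q$. Hence there is $D'=D'(D,Q)$ such that
\begin{equation}\label{move}
\delta(x,x')\leq D\quad\Longrightarrow\quad\delta(xs,x's')\leq D'\qquad(s,s'\in Q).
\end{equation}
Define
\[
W_D(g)=\{x\in M:\delta(x,xg)\leq D\}.
\]

\begin{thm}[Short pairs are rare]\label{rare}
Suppose that $(\Gamma,d)$ is unbounded and coarsely embeds in Hilbert space. For every $D$ there is $\kappa>0$ such that $m(W_D(g))\leq e^{-\kappa|g|}$ whenever $|g|$ is sufficiently large.
\end{thm}

\head{Root groups}
Let $\Phi$ be the relative root system. For $\beta\in\Phi$, let $U_\beta\subseteq G$ be the root group, whose weights are $\beta$ and possibly $2\beta$. The set $\Psi=\{\alpha\in\Phi:2\alpha\notin\Phi\}$ is a reduced irreducible root system of rank $r$.

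By \cite[Th\'eor\`eme 7.2]{BT}, our split torus is a maximal torus of a split semisimple subgroup with root system $\Psi$. Thus each $\alpha\in\Psi$ gives a homomorphism $\mathrm{SL}_2(k)\to G$. We write $u_\alpha(t)$, $u_{-\alpha}(t)$ and $\alpha^\vee(t)$ for the images of the upper unipotent, lower unipotent and diagonal matrices. Put $E_\alpha=u_\alpha(k)\subseteq U_\alpha$.

\begin{lem}\label{gen}
Let $U^+$ and $U^-$ be the unipotent radicals of opposite proper parabolic subgroups containing $A$.
\begin{itemize}
\item[(i)] Every compact subset of $G$ lies in a finite product of compact subsets of $U^+$ and $U^-$.
\item[(ii)] For any $\alpha\in\Psi$, the group $G$ is a finite product of compact sets and copies of $E_\alpha$.
\item[(iii)] $G=(U^+U^-)^{n_0}$ for some $n_0$.
\end{itemize}
\end{lem}

\begin{proof}
The groups $U^\pm$ generate $G$ \cite[I.1.5 and I.2.3]{Mar}. By Baire's theorem some finite product of compact subsets of $U^\pm$ has nonempty interior, and (i) follows.

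Each $\alpha^\vee(t)$ is a product of six elements of $E_{\pm\alpha}$. The Weyl conjugates of $\alpha^\vee(k^\times)$ generate a cocompact subgroup of the abelian group $A$, and the Weyl conjugates of $E_\alpha$ are conjugate in $G$. So (ii) follows from the Cartan decomposition.

For (iii), choose $\alpha$ with $E_\alpha\subseteq U^+$ and combine (i) and (ii).
\end{proof}

\head{A Kazhdan pair}
The system $\Psi$ has a closed subsystem of type $A_2$ or $C_2$. This gives a homomorphism with finite kernel from $\mathrm{SL}_3(k)$ or $\mathrm{Sp}_4(k)$ to $G$.

In that group take the stabilizer of a plane, Lagrangian in the second case. Let $V\subseteq G$ be the image of its abelian unipotent radical. Let $L\subseteq G$ be the image of the subgroup $\mathrm{SL}_2(k)$ of its Levi factor. The centre of the Levi factor provides an element $a\in A$ that commutes with $L$ and satisfies $a^nva^{-n}\to1$ for $v\in V$. Note that $V$ contains some $E_\alpha$.

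\begin{lem}\label{kaz}
There are a finite set $\Sigma\subseteq L$ and a constant $C_1$ such that every finite positive measure $\sigma$ on the dual group $\widehat V$ satisfies
\[
\sigma(\widehat V\setminus\{0\})\leq C_1\max_{l\in\Sigma}\|l\sigma-\sigma\|.
\]
\end{lem}

\begin{proof}
If not, normalized restrictions of measures to $\widehat V\setminus\{0\}$ accumulate on an $L$--invariant mean on the Borel subsets of $\widehat V\setminus\{0\}$. There is no such mean, by \cite[Sections 1.4 and 1.5]{BHV}.
\end{proof}

Let
\[
U=\{g:a^nga^{-n}\to1\},\qquad U^-=\{g:a^{-n}ga^{n}\to1\}.
\]
These are the unipotent radicals of opposite parabolic subgroups, and $V\subseteq U$. The group $U$ is the product, in a fixed order, of the groups $U_\beta\subseteq U$ with $\beta$ indivisible. The product map preserves Haar measure.

Choose compact neighborhoods $O_\beta$ of the identity in these $U_\beta$, and put
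\[
O=\prod O_\beta,\qquad B_t=a^{-t}Oa^t\quad(t\in\mathbb Z).
\]
After replacing $a$ by a power, we have $B_tB_t\subseteq B_{t+1}$. Conjugating by $a$ and using continuity of translation in $L^1(U)$ gives
\begin{equation}\label{folner}
\sup_{t}\ \sup_{w\in B_{t-j}}\|B_tw-B_t\|\longrightarrow0\qquad(j\to\infty).
\end{equation}

\section{Spreading of returns}\label{s3}

\head{Boxes}
A \emph{box} is either an $A$--conjugate of some $O_\beta$, or a ball $\{u_\alpha(t):|t|_k\leq R\}$ in some $E_\alpha$. There is a constant $C_0$ such that each box $B$ contains $B_*^{-1}B_*$ for a compact set $B_*$ with $\vol B\leq C_0\vol B_*$. Here volume is measured in $U_\beta$ or $E_\alpha$.

A box has \emph{size at most} $\tau$ if $|b|\leq\tau$ for all of its elements. Fix $c>0$ so small that
\[
E_\alpha[\tau]=\{u_\alpha(t):|t|_k\leq e^{c\tau}\}
\]
has size at most $\tau$ for all $\alpha$ and all large $\tau$.

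For a probability measure $\mu$ on $G$, let
\[
\Ret(\mu,D,q)=\{x\in M:\mu\{b:\delta(x,xb)\leq D\}\geq q\}.
\]

\head{From short pairs to returns}
Two short pairs that nearly share one endpoint make a third.

\begin{lem}\label{first}
Given $D$ and a compact set $Q\subseteq G$, there is $D'$ with the following property. If $g\in G$ and $B$ is a box with $g^{-1}Bg\subseteq Q$, then for all $q>0$,
\[
m\big(W_D(g)\setminus\Ret(B,D',q)\big)\leq C_0q.
\]
\end{lem}

\begin{proof}
Suppose that $b\in B$ and that $x$ and $xb$ both lie in $W_D(g)$. Since $xbg=xg(g^{-1}bg)$, the triangle inequality and \eqref{move} give $\delta(x,xb)\leq D'$ for a suitable $D'$.

Let $Z$ be the set to be estimated. For $z\in M$, let $I(z)=\{b\in B_*:zb\in Z\}$. If $b_0\in I(z)$, then the previous paragraph applies to $x=zb_0$ and every element of $b_0^{-1}I(z)\subseteq B$. As $x\notin\Ret(B,D',q)$, we get $\vol I(z)\leq q\vol B$. Integration over $z$ gives $m(Z)\vol B_*\leq q\vol B$.
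\end{proof}

\head{From one root to another}
A large element of $E_\alpha$ is close to an element of $A$. This lets us apply Lemma \ref{first} a second time.

\begin{lem}\label{acute}
There is $\kappa_0>0$ such that for every $D$ there is $D'$ with the following property. Let $\alpha\in\Psi$ and $\beta\in\Phi$ satisfy $\langle\beta,\alpha^\vee\rangle>0$. Let $\tau$ be large, let $B\subseteq U_\beta$ be a box of size at most $\kappa_0\tau$, and let $e^{-\kappa_0\tau}\leq q\leq1$. Then
\[
m\big(\Ret(E_\alpha[\tau],D,q)\setminus\Ret(B,D',q^2)\big)\leq2C_0q.
\]
\end{lem}

\begin{proof}
Let $|t|_k\geq e^{c\tau/2}$ and put $v=u_{-\alpha}(1/t)$. A computation in $\mathrm{SL}_2$ gives
\[
u_\alpha(t)=v\,\alpha^\vee(t)\,w\,v,
\]
where $w$ is the image of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.

We claim that for small $\kappa_0$, the elements $\alpha^\vee(t)^{-1}b\,\alpha^\vee(t)$ and $b^{-1}vb$ with $b\in B$ lie in a fixed compact set. To see this, use a faithful representation with a basis of weight vectors. The entries of $b^{\pm1}$ are $O(e^{C\kappa_0\tau})$ for a constant $C$. Conjugation by $\alpha^\vee(t)^{-1}$ multiplies each nonzero entry of $b-1$ by a negative power of $t$. The entries of $v-1$ are $O(|t|_k^{-1})$. The claim follows.

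By \eqref{move}, if $x\in W_D(u_\alpha(t))$ then $xv\in W_{D_1}(\alpha^\vee(t))$. By Lemma \ref{first}, $xv\in\Ret(B,D_2,q^2)$ for all such $x$ outside a set of measure $C_0q^2$. Since $xvb=xb(b^{-1}vb)$, that implies $x\in\Ret(B,D',q^2)$. The constants $D_1,D_2,D'$ depend only on $D$.

So the set $Z$ to be estimated satisfies $m(Z\cap W_D(u_\alpha(t)))\leq C_0q^2$. Now average over $u_\alpha(t)\in E_\alpha[\tau]$. The parameters with $|t|_k<e^{c\tau/2}$ form a proportion $O(e^{-c\tau/2})$, which is at most $q/2$ if $\kappa_0$ is small. Hence $m(Z)\,q/2\leq C_0q^2$.
\end{proof}

\head{From a small set to a large one}
We can now move returns around $M$. The important point is that the radius $D'$ below does not depend on $p$.

\begin{prop}[Spreading]\label{spread}
Given $D$ and a compact set $K\subseteq M$, there are positive constants $\kappa,D',J,C$ with the following property. Let $g\in A$, with $T=|g|$ large, and suppose that $m(W_D(g))\geq p>0$. Let $B$ be either a box of size at most $\kappa T$, or a set $B_t$ with $0\leq t\leq\kappa T$. Then, for $e^{-\kappa T}\leq q\leq1/2$,
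\begin{equation}\label{spr}
m\big(K\setminus\Ret(B,D',q^J)\big)\leq Cq/p.
\end{equation}
\end{prop}

\begin{proof}
Join two roots of $\Psi$ if they make an acute angle. The resulting graph is connected. Indeed, consecutive roots make an acute angle in each irreducible system of rank two, and $\Psi$ is irreducible of rank at least two.

Let $\tilde\alpha\in\Psi$ be the highest root for some ordering of $\Phi$. Let $N^\pm$ be the unipotent radicals of the corresponding minimal parabolic subgroups. Then $E_{\pm\tilde\alpha}$ is central in $N^\pm$. So \eqref{move} shows that, for $n$ in a compact subset of $N^\pm$,
\begin{equation}\label{centre}
\Ret(E_{\pm\tilde\alpha}[\tau],D_1,q)\,n\subseteq\Ret(E_{\pm\tilde\alpha}[\tau],D_2,q),
\end{equation}
where $D_2$ depends only on $D_1$ and the compact set.

Write $W=W_D(g)$, and note that $h\leq D$ on $W$. Choose a compact set $Q\subseteq G$ so large that
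\[
\vol\{s\in Q:xs\in Z\}\geq m(Z)
\]
for all $x$ with $h(x)\leq D$ and all Borel sets $Z\subseteq K$. By Lemma \ref{gen}(i), each $s\in Q$ is a product $n_1\cdots n_j$ of elements taken alternately from fixed compact subsets of $N^+$ and $N^-$. The number $j$ depends only on $Q$.

Suppose first that $B$ is a box. There is $\alpha\in\Psi$ with $\log|\alpha(g)|_k$ at least a fixed multiple of $T$. So Lemma \ref{first} puts $W$ inside $\Ret(E_\alpha[\tau],D_1,q)$, up to measure $C_0q$, with $\tau$ a fixed multiple of $T$. We continue as follows.
\begin{itemize}
\item Apply Lemma \ref{acute} along a path in the graph from $\alpha$ to $\tilde\alpha$, and translate by $n_1$ using \eqref{centre}.
\item Apply it along a path from $\tilde\alpha$ to $-\tilde\alpha$, and translate by $n_2$. Carry on in this way through $n_j$.
\item Pass to the root of $\Psi$ that is a positive multiple of the root of $B$, and apply Lemma \ref{acute} once more to reach $B$.
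\end{itemize}
The number of steps is bounded in terms of $Q$. Each use of Lemma \ref{acute} multiplies $\tau$ by $\kappa_0$, squares the density, and discards a set of measure at most $2C_0q$. All its hypotheses hold if $\kappa$ is small enough. Thus there are $D',J,C'$, independent of $s\in Q$, such that
\[
m\big(Ws\setminus\Ret(B,D',q^J)\big)\leq C'q.
\]
For $Z=K\setminus\Ret(B,D',q^J)$ we conclude that
\[
p\,m(Z)\leq\int_Qm(Ws\cap Z)\,ds\leq C'q\vol Q .
\]
This is \eqref{spr} for boxes.

The uniform measure on $B_t$ is a convolution of a fixed number of boxes of size $O(t+1)$. So it remains to show that if \eqref{spr} holds for measures $\mu_1$ and $\mu_2$ and all compact sets, then it holds for $\mu_1*\mu_2$, with new constants.

Apply it to $\mu_1$ and $K$, obtaining $D_1$ and $J_1$. Apply it to $\mu_2$ and $\{h\leq D_1\}$, with $q^{J_1+1}$ in place of $q$, obtaining $D_2$ and $J_2$. The second exceptional set $Z_2$ has measure $O(q^{J_1+1}/p)$. By Markov's inequality,
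\[
\mu_1\{b:xb\in Z_2\}\leq q^{J_1}/2
\]
for all $x$ outside a set of measure $O(q/p)$. Suppose that $x$ satisfies this and lies in $\Ret(\mu_1,D_1,q^{J_1})$. Then $\delta(x,xb_1b_2)\leq D_1+D_2$ with $\mu_1\times\mu_2$--probability at least $\frac12q^{J_1+(J_1+1)J_2}$. This finishes the proof.
\end{proof}

\section{Entropy and invariance}\label{s4}

In this section and the next, assume that $(\Gamma,d)$ coarsely embeds in Hilbert space and that the estimate of Theorem \ref{rare} fails for some $D$. We will show that $d$ is bounded.

By the Cartan decomposition and \eqref{move}, after increasing $D$ there are $g_n\in A$ and numbers $p_n\to0$ such that
\[
|g_n|\to\infty,\qquad m(W_D(g_n))\geq p_n,\qquad\log(1/p_n)=o(|g_n|).
\]

\head{Covering a horosphere}
Frequent returns mean that a large piece of a $U$--orbit meets few bounded sets.

\begin{lem}\label{cover}
For every compact $K\subseteq M$ there are a constant $D_K$, integers $t_n\to\infty$, and sets $Z_n\subseteq K$ with $m(Z_n)\to0$, such that the following holds uniformly in $x\in G$. The points of $xB_{t_n}$ lying over $K\setminus Z_n$ can be partitioned into $e^{o(t_n)}$ Borel sets of $\delta$--diameter at most $D_K$.
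\end{lem}

\begin{proof}
Apply Proposition \ref{spread} with $q=p_n^2$ and $t_n=\lfloor\kappa|g_n|\rfloor$. Put $Z_n=K\setminus\Ret(B_{t_n},D',p_n^{2J})$, so that $m(Z_n)\leq Cp_n$.

If $xu\in xB_{t_n}$ lies over $K\setminus Z_n$, then the set
\[
\{u'\in B_{t_n+1}:\delta(xu,xu')\leq D'\}
\]
has volume at least $p_n^{2J}\vol B_{t_n}$. These sets are disjoint for points more than $2D'$ apart. The ratio $\vol B_{t+1}/\vol B_t$ is constant, so a maximal family of such points has $O(p_n^{-2J})$ members. Take $D_K=4D'$.
\end{proof}

\head{A test function}
Fix $0<\e<1/10$. Choose a continuous, compactly supported function $\chi\geq0$ on $G$ such that
\[
\theta(x)=\sum_{\gamma\in\Gamma}\chi(\gamma^{-1}x)
\]
is at most $1$ everywhere, and equals $1$ outside a subset of $M$ of measure $\e^2$. Let $K\subseteq M$ be the support of $\theta$. Take $D_K$, $t_n$ and $Z_n$ from Lemma \ref{cover}.

Choose $R\geq D_K$ so large that:
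\begin{itemize}
\item $d(\gamma,\pi(x))\leq R$ whenever $\chi(\gamma^{-1}x)>0$;
\item $d(\pi(x),\pi(xl))\leq R$ whenever $x\in K$ and $l\in\Sigma$.
\end{itemize}

There is a map $\zeta$ from $\Gamma$ to the unit sphere of a real Hilbert space such that
\[
\|\zeta(\gamma)-\zeta(\gamma')\|\leq\e\ \text{ if }d(\gamma,\gamma')\leq R,
\qquad
|\langle\zeta(\gamma),\zeta(\gamma')\rangle|\leq\e\ \text{ if }d(\gamma,\gamma')\geq R',
\]
for some $R'$. It comes from the positive definite kernel $\exp(-t\|f(\gamma)-f(\gamma')\|^2)$, where $f$ is a coarse embedding and $t$ is small; see \cite{DG}. Define
\[
\xi(x)=\sum_{\gamma\in\Gamma}\chi(\gamma^{-1}x)\zeta(\gamma),
\qquad
\rho(x,x')=\sup_{\gamma\in\Gamma}\|\xi(\gamma x)-\xi(\gamma x')\|.
\]
Then $\|\xi\|\leq1$, and $\rho$ is a $\Gamma$--invariant pseudometric on $G$ that is bounded by $2$. The sum has a bounded number of nonzero terms, and $\|\xi(x)-\theta(x)\zeta(\pi(x))\|\leq\e$. This gives the following properties.

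\begin{itemize}
\item[(a)] $\rho(x,xg)\to0$ as $g\to1$, uniformly in $x$.
\item[(b)] If $d(\pi(x),\pi(x'))\leq R$, then $\rho(x,x')\leq|\theta(x)-\theta(x')|+3\e$. If $x$ and $x'$ both lie outside $K$, then $\rho(x,x')=0$.
\item[(c)] $\int_M\rho(x,xl)^2\,dm(x)\leq(5\e)^2$ for $l\in\Sigma$.
\item[(d)] If $\theta(x)=1$, then $\|\xi(x)\|\geq1-\e$. There is $D_\e$ such that $\langle\xi(x),\xi(x')\rangle\leq\e$ whenever $\delta(x,x')>D_\e$.
\end{itemize}

\head{Comparing measures}
For a finite set $F\subseteq V$, put
\[
\rho_F(x,x')=\max_{v\in F}\rho(xv,x'v).
\]
For compactly supported probability measures $\mu,\mu'$ on $G$, let $\mathsf W_F(\mu,\mu')$ be the infimum of the expectation of $\rho_F$ over all couplings of $\mu$ and $\mu'$. Define
\[
\Delta_F(\mu,\mu')=\int_M\mathsf W_F(x\mu,x\mu')\,dm(x).
\]
The integrand is continuous by (a). The function $\Delta_F$ is a pseudometric, it is convex in each variable, and it is at most $\|\mu-\mu'\|$. Since $m$ is $G$--invariant,
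\begin{equation}\label{left}
\Delta_F(g\mu,g\mu')=\Delta_F(\mu,\mu')\qquad(g\in G).
\end{equation}

The next lemma finds a range of scales over which the horosphere gains almost no entropy.

\begin{lem}\label{plateau}
There are integers $s_n\geq0$ and $j_n\to\infty$, and probability measures $\eta_n$ on $B_{s_n+1}$, such that for every finite $F\subseteq V$,
\[
\limsup_{n\to\infty}\ \sup_{u\in B_{s_n+3j_n}}\Delta_F(u\eta_n,\eta_n)\leq8\e.
\]
\end{lem}

\begin{proof}
Fix $x\in G$ for the moment. Label the points of $xB_{t_n}$ as follows. All points lying outside $K$ receive one label. All points lying over $Z_n$ receive the label \emph{bad}. Any other point is labelled by the part of the partition in Lemma \ref{cover} that contains it, together with the value of $\lfloor\theta/\e\rfloor$.

The number of labels is at most some $\ell_n=e^{o(t_n)}$ that is independent of $x$, and we may take $\ell_n\geq2$. By (b), two points with the same label, other than bad, are at $\rho$--distance at most $4\e$.

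Choose nested finite sets $F_n\subseteq V\cap B_{t_n-1}$ whose union is dense in $V$, and integers $j=j_n\to\infty$. Let them grow so slowly that
\[
\#F_n\cdot m(Z_n)\to0,\qquad j\cdot\#F_n\cdot\log\ell_n=o(t_n).
\]
Put $I=\lfloor(t_n-2)/4j\rfloor$. Let $b_1,\dots,b_I$ be independent, with $b_i$ uniform on $B_{4ji}$. Let $\omega_i$ be the law of $b_i\cdots b_1$, and put $u_i=b_I\cdots b_{i+1}$. Empty products equal $1$. By induction, $\omega_i$ is supported in $B_{4ji+1}$. In particular $u_0F_n\subseteq B_{t_n}$.

Let $\Lambda$ be the list of the labels of the points $xu_0v$ with $v\in F_n$. Let $P_i$ be its conditional law given $b_{i+1},\dots,b_I$. The chain rule for entropy and Pinsker's inequality give
\[
\sum_{i=1}^I\E\|P_{i-1}-P_i\|^2\leq2\,\#F_n\log\ell_n .
\]
The law $P_i$ is the distribution of the list under $xu_i\omega_i$, and $P_{i-1}$ is its distribution under $xu_ib_i\omega_{i-1}$. Couple these two measures so that the lists agree as often as possible. This shows that
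\[
\mathsf W_{F_n}(xu_ib_i\omega_{i-1},\,xu_i\omega_i)\leq4\e+\|P_{i-1}-P_i\|+2P_i(\text{some label is bad}).
\]
Now take expectations, average over $i$, and integrate over $x\in M$. By \eqref{left},
\[
\frac1I\sum_{i=1}^I\E\,\Delta_{F_n}(b_i\omega_{i-1},\omega_i)
\leq4\e+\Big(\frac{2\,\#F_n\log\ell_n}{I}\Big)^{1/2}+2\,\#F_n\cdot m(Z_n).
\]
The right side is $4\e+o(1)$. Choose an index $i$ whose term is at most the average, and put $s_n=4j(i-1)$ and $\eta_n=\omega_{i-1}$.

If $u\in B_{s_n+3j}$, then by \eqref{folner} the laws of $b_iu$ and $b_i$ differ by $o(1)$, uniformly in $u$. Using \eqref{left} again,
\begin{align*}
\Delta_{F_n}(u\eta_n,\eta_n)&=\E\,\Delta_{F_n}(b_iu\eta_n,b_i\eta_n)\\
&\leq\E\,\Delta_{F_n}(b_iu\eta_n,\omega_i)+\E\,\Delta_{F_n}(\omega_i,b_i\eta_n)\leq8\e+o(1).
\end{align*}
Finally, for fixed $F$ we have $\rho_F\leq\rho_{F_n}+o(1)$ uniformly, by (a) and density.
\end{proof}

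\head{Almost invariant measures}
From now on write $s=s_n$ and $j=j_n$. Call a sequence of probability measures $\mu_n$ on $B_{s+3j}$ \emph{admissible} if
\[
\sup_{w\in B_{s+1}}\|\mu_nw-\mu_n\|\to0 .
\]
For such a sequence, $\|\mu_n*\eta_n-\mu_n\|\to0$. Lemma \ref{plateau} and convexity then give $\Delta_F(\mu_n,\eta_n)\leq8\e+o(1)$. So any two admissible sequences satisfy
\begin{equation}\label{adm}
\Delta_F(\mu_n,\mu_n')\leq16\e+o(1).
\end{equation}

By \eqref{folner}, the sequence $B_{s+j}$ is admissible. So is $lB_{s+j}l^{-1}$ for fixed $l\in L$, since $l$ commutes with $a$. Define probability measures on $G$ by
\[
\nu_n=a^{s+2j}B_{s+j},\qquad \nu_n^l=a^{s+2j}\,lB_{s+j}l^{-1}.
\]
Then
\begin{equation}\label{conj}
l\nu_n=\nu_n^l\,l,\qquad\Delta_F(\nu_n^l,\nu_n)\leq16\e+o(1).
\end{equation}

\begin{lem}[Invariance]\label{inv}
For every $g\in G$ and every finite $F\subseteq V$,
\[
\limsup_{n\to\infty}\Delta_F(g\nu_n,\nu_n)\leq16n_0\e,
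\]
where $n_0$ is given by Lemma \ref{gen}(iii) for $U$ and $U^-$.
\end{lem}

\begin{proof}
By \eqref{left} and the triangle inequality, the left side is subadditive in $g$. So it is enough to bound it by $16\e$ on $U$ and by $0$ on $U^-$.

Let $g\in U$. Then $a^{-s-2j}ga^{s+2j}\in B_{s+2j+O(1)}$, so the sequence $(a^{-s-2j}ga^{s+2j})B_{s+j}$ is admissible. Apply \eqref{adm} and \eqref{left}.

Let $g\in U^-$. Note that $\nu_n$ is the law of $a^jua^{s+j}$ with $u$ uniform on $O$. Let $P^-$ be the parabolic subgroup with unipotent radical $U^-$. Let $p$ be independent of $u$ and uniform on a small compact neighborhood of the identity in $P^-$. Let $\tilde\nu_n$ be the law of $a^jupa^{s+j}$.

The elements $a^{-t}pa^t$ with $t\geq0$ are uniformly close to $1$. By (a), we can therefore make $\Delta_F(\tilde\nu_n,\nu_n)$ as small as we like, uniformly in $n$, by shrinking the neighborhood. By \eqref{left}, the same bound holds for $\Delta_F(g\tilde\nu_n,g\nu_n)$.

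The law of $up$ is absolutely continuous on $G$, and $a^{-j}ga^j\to1$. Continuity of translation in $L^1(G)$ gives $\|g\tilde\nu_n-\tilde\nu_n\|\to0$. Hence $\Delta_F(g\nu_n,\nu_n)\to0$.
\end{proof}

\section{Proof of Theorem \ref{rare}}\label{s5}

We keep the assumptions and notation of Section \ref{s4}. Call a set $S\subseteq G$ \emph{tame} if
\[
\inf_{g\in S}m(W_D(g))\to1\qquad(D\to\infty).
\]

\head{Spectral measures}
The function $\xi$ is not equivariant, so it does not give a unitary representation of $G$. Its restrictions to $V$--orbits still have spectral measures, and these are all that Kazhdan's argument needs.

\begin{lem}\label{tame}
The group $V$ is tame.
\end{lem}

\begin{proof}
We write $V$ additively when convenient. Consider the finitely many sequences $\nu_n$, $\nu_n^l$ and $\nu_n^l\,l$, with $l\in\Sigma$. If $\mu_n$ is any one of them, then $\|\mu_nv-\mu_n\|\to0$ for each $v\in V$. This follows from \eqref{folner} and the fact that $L$ normalizes $V$.

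Let $z_n=xg$, where $x\in\mathcal F$ has law $m$ and $g$ is independent with law $\mu_n$. The image of $z_n$ in $M$ has law $m$. By (a), the functions
\[
v\longmapsto\E\langle\xi(z_nv),\xi(z_n)\rangle
\]
are equicontinuous. After passing to a subsequence, they converge to a continuous function $\psi$. By asymptotic invariance,
\[
\E\langle\xi(z_nv),\xi(z_nw)\rangle\to\psi(v-w).
\]
So $\psi$ is positive definite, and it is the Fourier transform of a positive measure on $\widehat V$. Denote the measures obtained from $\nu_n$, $\nu_n^l$ and $\nu_n^l\,l$ by $\sigma$, $\sigma_l$ and $\sigma_l'$.

We compare these measures in total variation. Let $\varphi$ be a finitely supported complex function on $V$ whose Fourier transform is bounded by $1$ on $\widehat V$. Continuous characters are dense among all characters of $V$. So for any finite $F\subseteq V$, the matrix $(\varphi(v-w))_{v,w\in F}$ has operator norm at most $1$.

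For a function $f$ from $F$ to the unit ball of our Hilbert space, put
\[
\mathcal Q_F(f)=\frac1{\#F}\sum_{v,w\in F}\varphi(v-w)\langle f(v),f(w)\rangle .
\]
Then
\begin{equation}\label{quad}
|\mathcal Q_F(f)-\mathcal Q_F(f')|\leq2\Big(\frac1{\#F}\sum_{v\in F}\|f(v)-f'(v)\|^2\Big)^{1/2}.
\end{equation}
Take $f(v)=\xi(z_nv)$. Let $n\to\infty$, and then let $F$ run through a F\o lner sequence of the group generated by the support of $\varphi$. The expectation of $\mathcal Q_F(f)$ converges to $\sum_v\varphi(v)\psi(v)$. Moreover, the norm of a complex measure $\tau$ on $\widehat V$ is the supremum of $|\sum_v\varphi(v)\widehat\tau(v)|$ over all such $\varphi$ \cite[Theorem 1.9.1]{Ru}.

By \eqref{quad}, the function $z\mapsto\mathcal Q_F(\xi(z\,\cdot))$ is $2$--Lipschitz for $\rho_F$. So \eqref{conj} and Lemma \ref{inv} give
\[
\|\sigma_l-\sigma\|\leq32\e,\qquad\|\sigma_l'-\sigma\|\leq32n_0\e.
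\]

Next let $z_n$ come from $\nu_n^l$, and compare $f(v)=\xi(z_nv)$ with $f'(v)=\xi(z_nvl)$. Since $z_nvl=z_nl(l^{-1}vl)$, the limiting spectral measure of $f'$ is $l\sigma_l'$, for the dual of the conjugation action. By \eqref{quad} and (c),
\[
\|l\sigma_l'-\sigma_l\|\leq10\e.
\]
Together, the three estimates give $\|l\sigma-\sigma\|\leq(32n_0+42)\e$ for every $l\in\Sigma$.

By Lemma \ref{kaz}, $\sigma(\widehat V\setminus\{0\})=O(\e)$, with a constant depending only on $G$. By (d), the total mass of $\sigma$ is at least $1-3\e$. Hence $\widehat\sigma(v)\geq1-O(\e)$ for every $v\in V$.

On the other hand, (d) gives $\widehat\sigma(v)\leq m(W_{D_\e}(v))+\e$. Thus $m(W_{D_\e}(v))\geq1-O(\e)$ for all $v\in V$. As $\e$ was arbitrary, $V$ is tame.
\end{proof}

Compact sets are tame by \eqref{move}. A product of two tame sets is tame, by the triangle inequality and the invariance of $m$. Since $V$ contains some $E_\alpha$, Lemma \ref{gen}(ii) shows that $G$ is tame.

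\head{From typical pairs to all pairs}
The following lemma completes the proof of Theorem \ref{rare}.

\begin{lem}\label{hopf}
If $G$ is tame, then $d$ is bounded.
\end{lem}

\begin{proof}
Choose $D$ with $m(W_D(g))\geq9/10$ for all $g$. Let $f^+$ and $f^-$ be weak$^*$ accumulation points in $L^\infty(G)$ of the functions
\[
x\longmapsto\frac1n\,\#\{1\leq i\leq n:\delta(1,xa^{\pm i})\leq D\}.
\]
They take values in $[0,1]$ and are invariant under right translation by $a$. Call $\gamma\in\Gamma$ a \emph{centre} of $x$ if
\[
f^+(\gamma^{-1}x)>1/2\quad\text{and}\quad f^-(\gamma^{-1}x)>1/2.
\]

For $x\in\mathcal F$ we have $\delta(1,xg)\leq\delta(x,xg)$. So $\int_{\mathcal F}f^\pm\geq9/10$, and $1$ is a centre on a set of measure at least $3/5$. It follows that every $\gamma\in\Gamma$ is a centre on a set of positive measure. The element $a$ acts ergodically on $M$ by the Howe--Moore theorem, so almost every $x$ has a centre.

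Fix $w\in U^-$. Then $xwa^i=xa^i(a^{-i}wa^i)$, and the last factor tends to $1$. By \eqref{move} there is $D_1$, independent of $w$, with the following property. If $d(\gamma,\gamma')>D_1$ and $i$ is large, then the inequalities
\[
\delta(\gamma,xa^i)\leq D\quad\text{and}\quad\delta(\gamma',xwa^i)\leq D
\]
cannot both hold. In that case $f^+(\gamma^{-1}x)+f^+(\gamma'^{-1}xw)\leq1$ almost everywhere. So for almost every $x$, any centre of $x$ is within $D_1$ of any centre of $xw$. The same holds for $w\in U$, using $f^-$.

By Lemma \ref{gen}(iii), for each $g\in G$ and almost every $x$, the centres of $x$ and $xg$ are within $2n_0D_1$ of each other. By Fubini's theorem there is a point $x_0$, with a centre $\gamma_0$, such that the centres of almost every point of $G$ are within $2n_0D_1$ of $\gamma_0$. Hence $d(\gamma,\gamma_0)\leq2n_0D_1$ for all $\gamma\in\Gamma$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{holes}}\label{s6}

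\head{Filling the cusps}
Under the hypothesis of Theorem \ref{main}, there are a continuous map $\varpi\colon X\to X$ and a constant $C$ such that
\begin{equation}\label{retract}
\dist(\varpi(z),\Gamma o)\leq C,\qquad\dist(z,\varpi(z))\leq C\big(1+\dist(z,\Gamma o)\big).
\end{equation}
If $\Gamma$ is cocompact, take the identity.

Otherwise $k$ has characteristic zero, and so it is archimedean, because lattices in $p$--adic groups are cocompact. Then $\Gamma$ is arithmetic \cite{Mar}, and we take Saper's retraction onto the cocompact central tile \cite{Sa}. It moves a point of a Siegel set back along the geodesic action of the split torus. The distance moved is at most linear in the distance to $\Gamma o$, because Siegel sets embed quasi-isometrically in $\Gamma\backslash X$ \cite{Le2}.

We also use that $m\{h>t\}$ decays exponentially in $t$ \cite{KM}.

\begin{proof}[Proof of Theorem \ref{main}]
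Suppose that $(\Gamma,d)$ is unbounded and has asymptotic dimension at most $r-1$. Then it coarsely embeds in Hilbert space, so Theorem \ref{rare} applies.

With $C$ as in \eqref{retract}, choose $\lambda$ such that $d(\gamma,\gamma')\leq\lambda$ whenever $\dist(\gamma o,\gamma'o)\leq2C+1$. Cover $\Gamma$ by $r$ families of sets of $d$--diameter at most $D$, distinct sets in one family being more than $\lambda$ apart. Color each element of $\Gamma$ by a family that covers it.

Extend $n\mapsto a_no$ to an affine map $\iota$ from $\mathbb R^r$ onto the flat of $A$. Let $T$ be a large integer. Let $M_T$ be the set of $x\in M$ such that $h(xa_n)\leq\sqrt T$ for all $n\in\{0,\dots,T\}^r$. By the decay of the cusps, $m(M_T)\to1$.

Fix $x\in G$ lying over $M_T$. For $z\in[0,T]^r$, choose $\gamma_z\in\Gamma$ with
\[
\dist(\gamma_zo,\varpi(x\iota(z)))\leq C.
\]
By uniform continuity, there is a cubical grid in $[0,T]^r$ so fine that $d(\gamma_z,\gamma_{z'})\leq\lambda$ for any two vertices $z,z'$ of one cell. Give each vertex $z$ the color of $\gamma_z$.

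The $r$--dimensional Hex theorem \cite{Ga} says that, for any coloring of the vertices with $r$ colors, two opposite faces are joined by a monochromatic chain of vertices in which consecutive vertices share a cell. The elements $\gamma_z$ along this chain lie in a single set of the cover. So there are $z,z'$ on opposite faces with $d(\gamma_z,\gamma_{z'})\leq D$.

Let $n,n'$ be integer points on those faces nearest to $z,z'$. Then $\|n-n'\|_\infty=T$. By \eqref{retract},
\[
\gamma_z=xa_ng,\qquad\gamma_{z'}=xa_{n'}g',\qquad|g|,|g'|=O(\sqrt T).
\]
The elements of $G$ of length $O(\sqrt T)$ are covered by translates $g_1Q$ of a fixed compact set $Q$. Here $g_1$ ranges over a set $\mathcal N_T$ of $e^{O(\sqrt T)}$ elements, each of length $O(\sqrt T)$. So by \eqref{move} there are $g_1,g_2\in\mathcal N_T$ with
\[
xa_ng_1\in W_{D'}\big(g_1^{-1}a_{n'-n}\,g_2\big),
\]
where $D'$ is independent of $x$ and $T$.

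For large $T$, the length of $g_1^{-1}a_{n'-n}g_2$ is at least a fixed multiple of $T$. Summing the estimate of Theorem \ref{rare} over $n,n',g_1,g_2$, we find $\kappa'>0$ such that
\[
m(M_T)\leq(T+1)^{2r}\,e^{O(\sqrt T)}\,e^{-\kappa'T}.
\]
This contradicts $m(M_T)\to1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{holes}]
(i) It suffices to treat one $\e$ at a time. Choose $H$ with $m\{h>H\}\leq\e/2$. By Theorem \ref{rare}, for each integer $D\geq1$ there is $R_D$ such that
\[
\sum_{\|n\|_\infty\geq R_D}m(W_D(a_n))\leq2^{-D-1}\e .
\]
Remove all of these sets $W_D(a_n)$ from $\{h\leq H\}$, and call the remainder $M'$. Then $m(M')\geq1-\e$. The action of $\mathbb Z^r$ on $M$ is ergodic. So for almost every $x$, the set $\Omega=\{n:xa_n\in M'\}$ has density $m(M')$.

Let $n,n'\in\Omega$. If $\|n-n'\|_\infty\geq R_D$, then $d(\pi(xa_n),\pi(xa_{n'}))>D-2H$. By \eqref{move}, the same distance is bounded above in terms of $\|n-n'\|_\infty$. So we have a coarse embedding.

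(ii) Let $Q$ be a compact neighborhood of the identity in $G$ that injects into $M$. If $x,x'\in Q$ and $d(1,\gamma)\leq D$, then $x\in W_{D'}(x^{-1}\gamma x')$ by \eqref{move}. For fixed $x$, the sets $x^{-1}\gamma Q$ are disjoint. Hence
\[
(\vol Q)^2\,\#\{\gamma:|\gamma|\leq T,\ d(1,\gamma)\leq D\}\leq\int_{|g|\leq T+O(1)}m(W_{D'}(g))\,dg .
\]
By Theorem \ref{rare}, the right side has exponential growth rate at most $\max(\mathfrak e-\kappa,0)<\mathfrak e$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{doubling}]
A doubling space has finite asymptotic dimension \cite{LS}. So Theorem \ref{rare} applies if the orbits are unbounded.

Choose $H$ with $m\{h\leq H\}\geq3/4$. Let $x$ have law $m$, and let $g,g'$ be independent of $x$ and of each other, and uniform in $\{|g|\leq T\}$. With probability at least $1/2$, both $h(x)$ and $h(xg)$ are at most $H$. In that event $d(\pi(x),\pi(xg))=O(T)$, because $\Gamma$ is undistorted in $G$ \cite{LMR}.

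By the doubling property, a $d$--ball of radius $O(T)$ is covered by $T^{O(1)}$ sets of uniformly bounded diameter. The Cauchy--Schwarz inequality then shows that, for some fixed $D$, we have $\delta(xg,xg')\leq D$ with probability at least $T^{-O(1)}$.

But this probability equals $\E\,m(W_D(g^{-1}g'))$. Since $\mathfrak e>0$, the event $|g^{-1}g'|\leq T/2$ has exponentially small probability. So the expectation is exponentially small by Theorem \ref{rare}, which is a contradiction.
\end{proof}

\begin{thebibliography}{BBBS}

\bibitem[BBBS]{BBBS} Saar Bader, Shaked Bader, U Bader, R Sauer, \emph{Fixed point properties and cohomology of Banach representations of arithmetic groups}, arXiv:2609.24951.

\bibitem[BCFS]{BCFS} U Bader, P-E Caprace, A Furman, A Sisto, \emph{Hyperbolic actions of higher-rank lattices come from rank-one factors}, arXiv:2206.06431.

\bibitem[BHV]{BHV} B Bekka, P de la Harpe, A Valette, \emph{Kazhdan's property (T)}, Cambridge University Press (2008).

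\bibitem[Bon]{Bon} M Bonamy, N Bousquet, L Esperet, C Groenland, C-H Liu, F Pirot, A Scott, \emph{Asymptotic dimension of minor-closed families and Assouad--Nagata dimension of surfaces}, J. Eur. Math. Soc. 26 (2024).

\bibitem[BT]{BT} A Borel, J Tits, \emph{Groupes r\'eductifs}, Publ. Math. IH\'ES 27 (1965).

\bibitem[BM]{BM} M Burger, N Monod, \emph{Bounded cohomology of lattices in higher rank Lie groups}, J. Eur. Math. Soc. 1 (1999).

\bibitem[Co]{Co} Y de Cornulier, \emph{On lengths on semisimple groups}, J. Topol. Anal. 1 (2009).

\bibitem[DG]{DG} M Dadarlat, E Guentner, \emph{Constructions preserving Hilbert space uniform embeddability of discrete groups}, Trans. Amer. Math. Soc. 355 (2003).

\bibitem[EK]{EK} M Einsiedler, A Katok, \emph{Invariant measures on $G/\Gamma$ for split simple Lie groups}, Comm. Pure Appl. Math. 56 (2003).

\bibitem[EF]{EF} A Eskin, B Farb, \emph{Quasi-flats and rigidity in higher rank symmetric spaces}, J. Amer. Math. Soc. 10 (1997).

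\bibitem[Fa]{Fa} B Farb, \emph{Group actions and Helly's theorem}, Adv. Math. 222 (2009).

\bibitem[Ga]{Ga} D Gale, \emph{The game of Hex and the Brouwer fixed-point theorem}, Amer. Math. Monthly 86 (1979).

\bibitem[Ha]{Ha} T Haettel, \emph{Hyperbolic rigidity of higher rank lattices}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

\bibitem[KV]{KV} V Kaimanovich, A Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. 11 (1983).

\bibitem[KM]{KM} D Kleinbock, G Margulis, \emph{Logarithm laws for flows on homogeneous spaces}, Invent. Math. 138 (1999).

\bibitem[LS]{LS} U Lang, T Schlichenmaier, \emph{Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions}, Int. Math. Res. Not. (2005).

\bibitem[Le1]{Le1} E Leuzinger, \emph{Kazhdan's property (T), $L^2$-spectrum and isoperimetric inequalities for locally symmetric spaces}, Comment. Math. Helv. 78 (2003).

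\bibitem[Le2]{Le2} E Leuzinger, \emph{Tits geometry, arithmetic groups, and the proof of a conjecture of Siegel}, J. Lie Theory 14 (2004).

\bibitem[LMR]{LMR} A Lubotzky, S Mozes, M\,S Raghunathan, \emph{The word and Riemannian metrics on lattices of semisimple groups}, Publ. Math. IH\'ES 91 (2000).

\bibitem[Man]{Man} J\,F Manning, \emph{Quasi-actions on trees and property (QFA)}, J. London Math. Soc. 73 (2006).

\bibitem[Mar]{Mar} G Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer (1991).

\bibitem[NZ]{NZ} A Nevo, R Zimmer, \emph{A structure theorem for actions of semisimple Lie groups}, Ann. of Math. 156 (2002).

\bibitem[Qu]{Qu} J-F Quint, \emph{Propri\'et\'e de Kazhdan et sous-groupes discrets de covolume infini}, Trav. Math. 14 (2003).

\bibitem[Ro]{Ro} J Roe, \emph{Lectures on coarse geometry}, Amer. Math. Soc. (2003).

\bibitem[Ru]{Ru} W Rudin, \emph{Fourier analysis on groups}, Interscience (1962).

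\bibitem[Sa]{Sa} L Saper, \emph{Tilings and finite energy retractions of locally symmetric spaces}, Comment. Math. Helv. 72 (1997).

\bibitem[Wo]{Wo} K Wortman, \emph{Quasiflats with holes in reductive groups}, Algebr. Geom. Topol. 6 (2006).

\end{thebibliography}

\end{document}
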